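\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
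\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Gaussian maximizers for the Strichartz inequalities\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the best constant in the $L^2\to L^q_tL^r_x$ Strichartz inequality for the free Schr\"odinger equation on $\R^d$, for all sufficiently large $d$ and every admissible pair with $2+d^{-c}\leq q<\infty$, where $c>0$ is an absolute constant. Gaussians are the only maximizers, and no symmetry of the data is assumed. This proves a conjecture of Gon\c{c}alves in high dimensions, outside a shrinking neighbourhood of the endpoint $q=2$. The diagonal case $q=r$ lies in that neighbourhood and remains open.

The main tool is a stochastic flow, defined on the generating function of the Hermite polynomials, which would improve any non-Gaussian maximizer.
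\end{abstract}

\tableofcontents

\section{Introduction}

Space-time estimates are among the basic tools in the theory of dispersive equations. Their best constants are rarely known. The usual way to find them is to expand an even power of the solution and to use Plancherel's theorem, and this is possible only in low dimensions. In this article we work at the opposite end, where the dimension is large and the spatial exponent is close to $2$. We consider the Strichartz inequality
\begin{equation}\label{eq:Str}
 \|e^{it\Delta}f\|_{L^q_tL^r_x(\R\times\R^d)}\leq \mathbf{S}_{q,r}\|f\|_{L^2(\R^d)},\qquad \frac2q+\frac dr=\frac d2,
\end{equation}
which for $d\geq3$ holds for all $2\leq q\leq\infty$ (see \cite{Str,KT}). For $2<q<\infty$ the best constant $\mathbf{S}_{q,r}$ is attained, by a theorem of Shao \cite[Corollary 1.8]{Shao}. By a \emph{Gaussian} we mean a non-zero multiple of $e^{-z|x|^2+u\cdot x}$ with $\Re z>0$ and $u\in\C^d$.

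\begin{question}
Are the maximizers of \eqref{eq:Str} the Gaussians?
\end{question}

The answer is yes for $(q,r,d)=(6,6,1)$ and $(4,4,2)$ by Foschi \cite{Fos} and Hundertmark--Zharnitsky \cite{HZ} (see also \cite{OT}), and for $(8,4,1)$ by Carneiro \cite{Car} and Bennett--Bez--Carbery--Hundertmark \cite{BBCH}. A positive answer was conjectured in \cite[Conjecture 1.7]{HZ} for $q=r$, and by Gon\c{c}alves \cite[Conjecture 1]{Gon} for all admissible pairs. The closest work to ours is that of Gon\c{c}alves, Negro and Oliveira e Silva \cite{GNO}. They disprove the conjecture for large $r$ in dimensions $d\leq4$. For $d\geq6$ they show that Gaussians are always stable \emph{local} maximizers, and they leave the global problem open. We obtain the following result (for the proof see Section \ref{sec:main}):

\begin{thmA}[Best constant and maximizers]
Let $c=10^{-4}$. There is a number $d_0$ such that for all $d\geq d_0$ and all admissible pairs $(q,r)$ with
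\begin{equation}\tag{Q}\label{eq:Q}
 2+d^{-c}\leq q<\infty
\end{equation}
we have
\[
 \mathbf{S}_{q,r}=2^{-1/q}\Big(\frac2r\Big)^{d/(2r)},
\]
and the maximizers of \eqref{eq:Str} are exactly the Gaussians.
\end{thmA}

In particular, for each fixed $q\in(2,\infty)$ the conjecture holds in all but finitely many dimensions. We do not compute $d_0$. We prove nothing for $2\leq q<2+d^{-c}$, and this range contains the diagonal exponent $q=r=2+\frac4d$ of \cite{HZ}.

To describe the main step we write $f=F\gamma^{1/2}$, where $\gamma$ is the standard Gaussian density. The Schr\"odinger evolution then becomes $F_\theta=e^{-i\theta\cN}F$, where $\cN=x\cdot\nabla-\Delta$. We call a unit vector $F\in L^2(\gamma)$ \emph{centered} if $\langle\nabla F,F\rangle=0$. Its \emph{energy} and its \emph{phase energy} are
\[
 N=\|\nabla F\|^2,\qquad J(F)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{\R^d}\Big|\Im\frac{\nabla F_\theta}{F_\theta}\Big|^2|F_\theta|^2\gamma\,dx\,d\theta .
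\]
In Section \ref{sec:flow} we define a Markov process $F^{(s)}$ of centered unit vectors. Along this process the Strichartz norm grows in the mean at a rate proportional to $J$, up to error terms. The difficulty is that $J$ vanishes on every real eigenfunction of $\cN$, so that an infinitesimal argument gives no gain. The next theorem says that $J$ cannot stay small. Let $\mathcal P$ be the set of functions $p(x)e^{u\cdot x}$ with $p$ a polynomial and $u\in\C^d$.

\begin{thmB}[Production of phase energy]
Let $d$ be large and let $F\in\mathcal P$ be a centered unit vector with $N\geq1/d$ and $\|\cN F\|\leq dN$. Then there is an $s$ with $d^{-6}/N\leq s\leq\min(2,14d/N)$ such that
\[
 \int_0^s\bE J(F^{(t)})\,dt\geq\frac{sN}{(\log d)^{200}}.
\]
\end{thmB}

The proof of Theorem B does not involve the Strichartz inequality, and we postpone it to Section \ref{sec:OT}. Sections \ref{sec:asym}--\ref{sec:small} contain a priori estimates for a maximizer. They make the error terms smaller than $N$ by a power of $d$, which beats the logarithm in Theorem B.

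Several of our tools have a history. The Gaussian formulation of \eqref{eq:Str} is that of \cite{Gon}. Testing the second variation of a centered maximizer against a family of directions supplied by the symmetry group follows Frank and Lieb \cite{FL}. The flow is the filtering equation of continuous heterodyne measurement (cf.\ \cite{Bel}), and it is an analogue for wave functions of Eldan's stochastic localization \cite{Eld}. Lemma \ref{lem:entropy} is an entropy version of Janson's proof \cite{Jan} of Beckner's inequality \cite{Bec}. Passing from an approximate Stein identity to bounds on transport and entropy is in the spirit of \cite{LNP}.

\medskip
Notation: $C$ and the constants in $O(\cdot)$ are absolute, $d$ is large, and $o(1)$ refers to $d\to\infty$, uniformly in $q$ and in the maximizer. We write $\Av$ for the mean over $\theta\in\R/2\pi\mathbb Z$, $\cW$ for the quadratic Wasserstein distance, $\KL$ for relative entropy and $I$ for relative Fisher information. For matrices, $|\cdot|$, $|\cdot|_{HS}$ and $|\cdot|_1$ are the operator, Hilbert--Schmidt and trace norms, and $\sG:\sD=\sum\sG_{ij}\sD_{ij}$.

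\section{The functionals $\Phi_{\lambda,\kappa}$}\label{sec:fun}

In this section we rewrite \eqref{eq:Str} in $\mathcal H=L^2(\R^d,\gamma\,dx)$ and compute its variations. Put $a=\nabla$ and $a^*=x-\nabla$, so that $\cN=a^*\cdot a$, $\Delta=a\cdot a$ and $\Delta^*=a^*\cdot a^*$. Put also $\rho=|x|^2/d-1$. Then
\begin{equation}\label{eq:ops}
\begin{gathered}
 d\rho=\Delta+2\cN+\Delta^*,\qquad \|\Delta G\|^2\leq\|\cN G\|^2+d\|aG\|^2,\\
 \|\Delta^*G\|^2=\|\Delta G\|^2+4\|aG\|^2+2d\|G\|^2.
\end{gathered}
\end{equation}
The inequality holds because $\cN(\cN+d-2)-\Delta^*\Delta$ is the square of the angular momentum.

Let $F$ be a unit vector. We abbreviate
\[
 N=\|aF\|^2,\qquad M=\|\cN F\|^2,\qquad Y=\|\Delta F\|^2,
\]
and note that $M\geq\max(N,N^2)$. The density $n_\theta=|F_\theta|^2\gamma$ is the law of the observable $X_\theta=e^{-i\theta}a+e^{i\theta}a^*$. We write $E_\theta$ for the integral against $n_\theta$, and $E=\Av E_\theta$. For another vector $G$, possibly $\C^d$-valued, $E^G_\theta$ and $E^G$ are defined in the same way with $|G_\theta|^2\gamma$. Where $F_\theta\neq0$ we put
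\[
 \xi=\frac{\nabla F_\theta}{F_\theta},\qquad \nu=\frac{\cN F_\theta}{F_\theta},\qquad k=\frac{\Delta F_\theta}{F_\theta},\qquad\text{so that}\quad x\cdot\xi=\nu+k.
\]
For $G=aF$, $\cN F$, $\Delta F$ the quotient $G_\theta/F_\theta$ equals $e^{i\theta}\xi$, $\nu$, $e^{2i\theta}k$, respectively.

We use three standard Gaussian inequalities (see \cite{BGL}). These are Gross's inequality $\int|G|^2\log(|G|^2/\|G\|^2)\gamma\leq2\|aG\|^2$, Nelson's inequality $\|G\|_{L^p(\gamma)}\leq(p-1)^{\ell/2}\|G\|$ for $p\geq2$ and polynomials of degree at most $\ell$, and Talagrand's inequality, which gives
\begin{equation}\label{eq:Tal}
 \cW(n_\theta,\gamma)^2\leq I(n_\theta|\gamma)\leq4N.
\end{equation}

Now define
\[
 U=2\pi e\,n_\theta^{2/d}=e^{-\rho}|F_\theta|^{4/d},\qquad \|U\|_\lambda=(E_\theta U^\lambda)^{1/\lambda}.
\]
For $0<\lambda\leq\kappa\leq1$ we set
\[
 A(\theta)=\|U\|_\lambda,\qquad \Phi_{\lambda,\kappa}(F)=\Av A^\kappa,\qquad \alpha=\frac{2\lambda}d,\quad r=2+2\alpha,\quad q=\frac{r\kappa}\lambda .
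\]
Then $q\geq r>2$, and $\Phi_{\lambda,\kappa}$ is a constant multiple of $\Psi^{q/2}$, where $\Psi(F)=\|F_\theta\gamma^{1/2}\|^2_{L^q_\theta L^r_x}$.

The pair $(q,r)$ is admissible exactly for $\kappa=1$, and in this case we write $\Phi=\Phi_{\lambda,1}$. Since $|e^{it\Delta}f|^2$ is the law of $X_0+tX_{\pi/2}$, the substitution $t=\tan\theta$ gives
\[
 \|e^{it\Delta}f\|^q_{L^q_tL^r_x}=\frac1{2e}\Phi(F),\qquad \Phi(1)=e(1+\alpha)^{-1/\alpha}\geq1 .
\]
The value $\Phi(1)$ corresponds to the constant in Theorem A. Condition \eqref{eq:Q} implies
\begin{equation}\label{eq:gap}
 1-\lambda\geq\tfrac14d^{-c}.
\end{equation}

All $\Phi_{\lambda,\kappa}$ are invariant under the Weyl operators $D_m=\exp(m\cdot a^*-\bar m\cdot a)$, $m\in\C^d$. The operators $\cN,\Delta,\Delta^*$ generate a projective action of $SL_2(\R)$ which transforms the pair $(X_0,X_{\pi/2})$ linearly. The star-shaped planar set with radial function $\sqrt A$ is covariant under this action and has area $\pi\Phi$, so $\Phi$ is invariant under it too. We call all these operators \emph{symmetries}. The orbit of the constants is the set of Gaussians.

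Finally we introduce the weights
\[
 V=(U/A)^\lambda,\qquad w=A^\kappa/\Phi_{\lambda,\kappa},\qquad W=wV,\qquad Z=\Phi_{\lambda,\kappa}W=A^{\kappa-\lambda}U^\lambda,
\]
and the probability averages $\EE_\theta g=E_\theta[Vg]$ and $\EE g=E[Wg]=\Av[w\,\EE_\theta g]$.

\begin{lemma}[Variations]\label{lem:var}
\begin{enumerate}
\item[\textup{(1)}] $\Psi$ is of class $C^2$ on $\mathcal H\setminus\{0\}$. With $g=G_\theta/F_\theta$ we have $\Psi(F+tG)/\Psi(F)=1+2t\Re\EE g+t^2Q(G)+o(t^2)$ as $t\to0$, where
\[
 Q(G)=\EE|g|^2+2\alpha\Var(\Re g)+(q-r)\Var(\EE_\theta\Re g)
\]
and the variances refer to $\EE$.
\item[\textup{(2)}] If $M<\infty$, then for almost every $\theta$
\begin{align}
 \EE_\theta\nu&=\EE_\theta|\xi|^2+\alpha\,\EE_\theta[(2\Re\xi-x)\cdot\xi],\label{eq:ibp1}\\
 \EE_\theta|x|^2&=\tfrac d{1+\alpha}+2\Re\EE_\theta[x\cdot\xi].\label{eq:ibp2}
\end{align}
\item[\textup{(3)}] If $M<\infty$, then $\mathcal D(F):=\frac12\sum_j\big(Q(a_jF)+Q(ia_jF)\big)-\Re\EE\nu$ satisfies
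\[
 \mathcal D(F)\geq\frac\alpha{1+\alpha}\Big(2\,\EE|\Im\xi|^2+\Re\EE k-2\,|\EE[e^{i\theta}\xi]|^2\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $q\geq r>2$, the $q$-th power of the $L^r$-norm is of class $C^2$. The formula follows by expanding first in $x$ and then in $\theta$.

(2) For polynomials this is integration by parts, using $\nabla n_\theta=(2\Re\xi-x)n_\theta$. By \eqref{eq:Str} and H\"older's inequality we may pass to the limit in the graph norm of $\cN$.

(3) We drop the last term of $Q$ and obtain
\[
 \mathcal D(F)\geq(1+\alpha)\EE|\xi|^2-\alpha|\EE[e^{i\theta}\xi]|^2-\Re\EE\nu .
\]
By \eqref{eq:ibp1} and $x\cdot\xi=\nu+k$,
\begin{equation}\label{eq:dir}
 (1+\alpha)\Re\EE\nu=\EE|\xi|^2+2\alpha\,\EE|\Re\xi|^2-\alpha\Re\EE k.
\end{equation}
Inserting this gives the claim.
\end{proof}

\section{An asymptotically sharp bound}\label{sec:asym}

From now on $m=\sqrt d$, $b=\frac m{m+1}$ and $\eps_0=d^{-1/3}$. Let $\mathcal U_\theta$ be the operator $e^{-i\theta\cN}$ transferred to $L^2(dx)$. Up to multiplication by unimodular functions it is a dilated Fourier transform, with kernel of modulus $(4\pi|\sin\theta|)^{-d/2}$. For $\frac1p=\frac12-\frac md$ the sharp Hausdorff--Young inequality \cite{Bec} gives
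\begin{equation}\label{eq:Beck}
 \|\mathcal U_\theta\|_{p'\to p}=(4\pi|\sin\theta|)^{-m}\big(p'^{1/p'}p^{-1/p}\big)^{d/2}\leq C(2\pi e|\sin\theta|)^{-m},
\end{equation}
because Beckner's constant equals $(2/e)^m\exp O(m^3/d^2)$.

\begin{lemma}\label{lem:Stein}
For all unit vectors $F$ and $G$, with $U$ formed from $F$,
\[
 \Av\,(E^G_\theta U^b)^{1/b}\leq1+\eps_0 .
\]
In particular $\Av\|U\|_b\leq1+\eps_0$ and $E^GU^b\leq2$. If $\lambda\leq b$, then also $E^GZ\leq2$.
\end{lemma}

\begin{proof}
We apply Stein's interpolation theorem \cite{Ste} to the operators
\[
 K_\zeta g(\theta)=c_\zeta\Av_\tau\big[|\sin\tau|^\zeta\,\mathcal U_\tau g(\theta-\tau)\big],\qquad c_\zeta=\frac{\sqrt\pi\,\Gamma(1+\zeta/2)}{\Gamma((1+\zeta)/2)}.
\]
The odd Fourier coefficients of $c_\zeta|\sin\tau|^\zeta$ vanish, and the one of order $2l$ is $\prod_{j=1}^{|l|}\frac{2j-2-\zeta}{2j+\zeta}$. Hence $K_\zeta$ is a contraction on $L^2_{\theta,x}$ for $\Re\zeta\geq-1$. For $\Re\zeta=m$ we have $|c_\zeta|\leq C|\zeta|$, so by \eqref{eq:Beck} the norm of $K_\zeta:L^1L^{p'}\to L^\infty L^p$ is at most $C|\zeta|(2\pi e)^{-m}$.

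We interpolate the family $\frac m{m+1+\zeta}K_\zeta$ at $\zeta=0$. The operator $K_0$ is the evolution composed with its adjoint, and so
\[
 \big\||G_\theta|^2\gamma\big\|_{L^{1/b}_\theta L^{d/(d-2b)}_x}\leq\tfrac{m+1}m(Cm)^{\frac1{m+1}}(2\pi e)^{-b}\leq\Big(\frac{1+\eps_0}{2\pi e}\Big)^b .
\]
This extends to vector-valued $G$ by the triangle inequality. Since $\|U^b\|_{L^{d/2b}(dx)}=(2\pi e)^b$, all claims follow from H\"older's inequality.
\end{proof}

In the rest of this section and in Sections \ref{sec:mom} and \ref{sec:small} we take $\kappa=1$ and assume \eqref{eq:Q}. A \emph{maximizer} is a unit vector maximizing $\Phi$. It satisfies $1\leq\Phi(F)\leq1+\eps_0$.

\begin{proposition}[Flatness]\label{prop:flat}
Every maximizer can be moved by a symmetry so that
\begin{equation}\label{eq:flat}
 \Av|A-1|+E\min(1,|U-1|)\leq d^{-1/50}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\lambda_1=\max(\lambda,\frac12)$, $A_1=\|U\|_{\lambda_1}$, $V_1=(U/A_1)^{\lambda_1}$ and $\delta=d^{-1/24}$. By \eqref{eq:gap}, the inequality $v^{1+t}\geq v+tv\log v$ and Pinsker's inequality,
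\[
 \|U\|_b/A_1\geq E_\theta V_1^{b/\lambda_1}\geq1+\tfrac1{10}d^{-c}(E_\theta|V_1-1|)^2 .
\]
Since $1\leq\Av A\leq\Av A_1\leq\Av\|U\|_b\leq1+\eps_0$, we get $\Av[A_1(E_\theta|V_1-1|)^2]\leq\delta^6$. Thus the set $\mathcal T=\{\theta:E_\theta|V_1-1|\leq\delta^2\}$ satisfies $\Av[A_1\one_{\mathcal T}]\geq1-\delta$.

For $\theta\in\mathcal T$ the set $\Omega_\theta=\{|U/A_1-1|\leq3\delta\}$ has $n_\theta$-measure at least $1-\delta$. Its volume is at most $\big(2\pi e/((1-3\delta)A_1)\big)^{d/2}$. For $\theta,\theta'\in\mathcal T$ we therefore obtain from \eqref{eq:Beck}
\[
 \tfrac12\leq\|\one_{\Omega_\theta}\mathcal U_{\theta-\theta'}\one_{\Omega_{\theta'}}\|_{2\to2}\leq C\Big((1-3\delta)\sqrt{A_1(\theta)A_1(\theta')}\,|\sin(\theta-\theta')|\Big)^{-m}.
\]
Let $K\subset\R^2$ be the closed convex hull of the points $\pm\sqrt{A_1(\theta)}(\cos\theta,\sin\theta)$, $\theta\in\mathcal T$. Then $|K|\geq\pi(1-\delta)$, and $|\det|\leq1+C\delta$ on $K\times K$. So $K$ is a convex body, and its rotation by $\frac\pi2$ lies in $(1+C\delta)K^\circ$.

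The Blaschke--Santal\'o inequality $|K||K^\circ|\leq\pi^2$ now gives $|K|\leq\pi(1+C\delta)$, and it is an equality up to $C\delta$. By Ivaki's stability theorem \cite{Iva}, a symmetric planar convex body with $|K||K^\circ|\geq\pi^2/(1+t)$, $t$ small, has Banach--Mazur distance at most $1+C\sqrt t$ from the disc. The construction of $K$ is covariant under $SL_2(\R)$. After a symmetry we thus have $A_1\leq1+C\sqrt\delta$ on $\mathcal T$.

It follows that the complement of $\mathcal T$ has measure $O(\sqrt\delta)$ and that $\Av|A_1-1|=O(\sqrt\delta)$. Together with $\Av(A_1-A)\leq\eps_0$ and the definition of $\Omega_\theta$ this proves \eqref{eq:flat}.
\end{proof}

For small $N$ there is a simpler bound, valid for every unit vector. The best constant in the Sobolev inequality $S_d\|f\|_{2d/(d-2)}^2\leq\|\nabla f\|_2^2$ is $S_d=\pi d(d-2)(\Gamma(\frac d2)/\Gamma(d))^{2/d}=\frac{\pi ed}2(1+O(\frac1d))$. Hence
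\begin{equation}\label{eq:Sob}
 A(\theta)\leq\|U\|_{\frac d{d-2}}\leq\Big(1+\frac Cd\Big)\frac{\|X_{\theta+\pi/2}F\|^2}d,
\end{equation}
where $\|X_\theta F\|\leq\sqrt d+2\sqrt N$ and $\Av\|X_\theta F\|^2=d+2N$.

\section{The second moment of a maximizer}\label{sec:mom}

In this section $F$ is a maximizer. We bound $M$ in terms of $N$.

\begin{lemma}\label{lem:EL}
We have $M<\infty$, and for all $G\in\mathcal H$
\begin{equation}\label{eq:EL}
 \EE[G_\theta/F_\theta]=\langle G,F\rangle,\qquad Q(G)\leq\|G\|^2 .
\end{equation}
The vectors $i\cN F$, $i(\Delta+\Delta^*)F$ and $(\Delta-\Delta^*)F$ lie in the kernel of the real quadratic form $\mathcal E(G)=\|G\|^2-Q(G)$.
\end{lemma}

\begin{proof}
The relations \eqref{eq:EL} are the first and second order conditions for a maximum of $\Psi/\|\cdot\|^2$. The first one says that all maximizers are fixed points of the $C^1$ map $\mathcal J=\nabla\Psi/(2\Psi(F))$, and $\mathcal J'(F)$ is the operator of the form $Q$.

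This operator is compact. Indeed $0\leq Q(G)\leq(q-1)E^GW$, and $W$ lies in the dual of $L^{q/2}L^{r/2}$, in which test functions are dense. For a test function in place of $W$ the form is compact by local smoothing \cite{CS}.

Suppose that $M=\infty$. Then $\|F_t-F\|/t\to\infty$ as $t\to0$, so the unit vectors $G^t=(F_t-F)/\|F_t-F\|$ tend weakly to zero. But $G^t-\mathcal J'(F)G^t\to0$ in norm, which contradicts compactness. Hence $M<\infty$. Differentiating the fixed point equation along one-parameter groups of symmetries gives the last claim.
\end{proof}

We now fix a normalization. First we center $F$ by a Weyl operator. The real Gram matrix of $X_0F$ and $X_{\pi/2}F$ is positive definite and has trace $2d+4N$. A symmetry makes it scalar. This minimizes $N$ on the orbit of $F$ and gives $\langle\Delta F,F\rangle=0$. There are two cases.
\begin{description}
\item[\normalfont\emph{Small energy}:] $N\leq d^{1-1/200}$. We keep this normalization.
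\item[\normalfont\emph{Large energy}:] $N>d^{1-1/200}$ on the whole orbit. We choose $F$ in the orbit centered and satisfying \eqref{eq:flat}.
\end{description}
In both cases $\Av|w-1|=o(1)$. In the first case this follows from \eqref{eq:Sob} and $\Av A\geq1$.

\begin{lemma}\label{lem:time}
We have
\begin{equation}\label{eq:time}
 \Av\big[w(\Im\EE_\theta\nu)^2\big]\leq C\alpha^2(dN+M),\qquad \sup_\theta|w-1|\leq C\frac{\sqrt{dN+M}}d,
\end{equation}
and $\EE|\nu|^2\geq(1-C\alpha)M$.
\end{lemma}

\begin{proof}
Put $j=\EE_\theta|\xi|^2$. By \eqref{eq:ibp2} we have $\EE_\theta|x|^2\leq2d+4j$, so \eqref{eq:ibp1} gives $|\EE_\theta\nu-j|\leq C\alpha(j+\sqrt{dj})$. As $\alpha\leq2/d$, this implies $j\leq C(1+|\EE_\theta\nu|)$ and then $j^2\leq C(j+\EE_\theta|\nu|^2)$. Therefore
\[
 (\Im\EE_\theta\nu)^2\leq C\alpha^2(dj+\EE_\theta|\nu|^2).
\]
By \eqref{eq:EL} we have $\EE|\xi|^2\leq N$ and $\EE|\nu|^2\leq M$, and the first estimate follows. The second one follows from $w'=qw\Im\EE_\theta\nu$ and $q\alpha=2r/d$. Finally $Q(i\cN F)=M$ gives
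\[
 M-\EE|\nu|^2\leq2\alpha M+Cq\alpha^2(dN+M)\leq C\alpha M.\qedhere
\]
\end{proof}

The next lemma says that a vector which almost saturates the weight $W$ must live where $F$ lives.

\begin{lemma}[Contiguity]\label{lem:cont}
Let $G$ be a unit vector with $E^GW\geq1-C\alpha$. Then $E^G|W-1|=o(1)$. Moreover, if $\Omega$ is a set of pairs $(\theta,x)$ with $E\one_\Omega=o(1)$, then $E^G\one_\Omega=o(1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Stein},
\[
 E^G[wV^{b/\lambda}]=\Phi(F)^{-1}\Av[A^{1-b}E^G_\theta U^b]\leq1+\eps_0 .
\]
As in Proposition \ref{prop:flat} we deduce $E^G[w(V\log V-V+1)]\leq Cd^c\eps_0$. So $E^G[w|V-1|]=o(1)$, and the first claim follows. It applies in particular to $G=F$. Hence $\EE\one_\Omega\leq\delta$ for some positive $\delta=o(1)$.

Put $p=(1+\alpha)/\alpha=qd/4$, so that $\frac1p+\frac2q\leq1$. For a function $\omega\geq0$, H\"older's inequality in $x$ and in $\theta$ gives
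\[
 E^G[\omega W]\leq(\EE\omega^p)^{1/p}\,\Psi(G)/\Psi(F)\leq(\EE\omega^p)^{1/p}.
\]
We take $\omega=\delta^{-1/p}$ on $\Omega$ and $\omega=1$ elsewhere. Then
\[
 1-C\alpha+p^{-1}\log(1/\delta)\,E^G[W\one_\Omega]\leq2^{1/p}.
\]
Thus $E^G[W\one_\Omega]\leq C/\log(1/\delta)$, which proves the second claim.
\end{proof}

\begin{proposition}[Second moment]\label{prop:mom}
With $\Lambda=(N+\sqrt{d(N+1)})\log^2d$ we have $M\leq4\Lambda N$.
\end{proposition}

\begin{proof}
We may assume $M>0$. By Lemma \ref{lem:time} the vector $G=\cN F/\sqrt M$ satisfies the hypothesis of Lemma \ref{lem:cont}. By \eqref{eq:Tal} we have $E\big||x|^2-d\big|\leq C\Lambda/\log^2d$. Hence the set where $\big||x|^2-d\big|>\Lambda/\log d$ has $E^G$-measure $o(1)$.

We can therefore choose $\theta$ such that $G$ is fixed up to $o(1)$ by the operators $e^{it(|X_\theta|^2-d)}$ and $e^{it(|X_{\theta+\pi/2}|^2-d)}$, for all $|t|\leq1/\Lambda$. Now use the factorization of a rotation into three shears,
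\[
 e^{-i\phi(\cN+d/2)}=e^{-\frac i4\tan\frac\phi2|X_\theta|^2}\,e^{-\frac i4\sin\phi\,|X_{\theta+\pi/2}|^2}\,e^{-\frac i4\tan\frac\phi2|X_\theta|^2}.
\]
Since $d\Lambda^{-3}=o(1)$, we find $\|e^{-i\phi\cN}G-G\|=o(1)$ for $|\phi|\leq1/\Lambda$. Averaging the square over $\phi$ shows that at least half of the spectral measure of $G$ lies in $[0,2\Lambda]$. Thus $M/2\leq\|\one_{\cN\leq2\Lambda}\cN F\|^2\leq2\Lambda N$.
\end{proof}

\section{Maximizers of small energy}\label{sec:small}

Let $F$ be a maximizer of small energy and put $\eps=d^{-1/4000}$. By Proposition \ref{prop:mom}, \eqref{eq:ops} and \eqref{eq:time},
\begin{equation}\label{eq:small}
 M\leq\eps^8dN,\qquad N\leq\eps^8d,\qquad Y\leq2dN,\qquad |w-1|\leq C\sqrt{N/d}.
\end{equation}
Our aim is to improve the bound on $Y$ by a power of $d$.

\begin{lemma}\label{lem:lin}
We have $\EE k=-\lambda\big(Y/d+O(\eps N)\big)$ and $\EE[\rho k]=Y/d+O(\eps N)$.
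\end{lemma}

\begin{proof}
We may assume $\int F\gamma\geq0$. Then $v=F-1$ satisfies $\|v\|^2\leq2\min(1,N)$. Write $v=v'+v''$, where $v'$ is the projection onto the polynomials of degree at most $\ell=\eps^3d$. By \eqref{eq:ops} and \eqref{eq:small}, the four vectors $v''$, $\Delta v''/d$, $\cN v''/d$ and $\Delta^*v''/d$ have norm $O(\eps\sqrt{N/d})$, and $\|\rho v'_\theta\|\leq C\sqrt{N/d}$.

\emph{Step 1.} We have $W=\Phi^{-\lambda}w^{1-\lambda}U^\lambda$. We claim that $U^\lambda$ may be replaced by $e^{-\lambda\rho}$ in both averages. For this it suffices to show
\begin{equation}\label{eq:P}
 \Av\int P\,|\Delta F_\theta|\,\gamma\leq C\eps N,\qquad\text{where }P=|U^\lambda-e^{-\lambda\rho}|\,|F_\theta|\,(\lambda^{-1}+|\rho|).
\end{equation}
We omit the index $\theta$. Since $e^{-\lambda\rho}(\lambda^{-1}+|\rho|)\leq C/\lambda$, we have everywhere
\[
 P\leq Cd^{-1}|v|(1+\log_+|v|)(1+|v|)^{4/d}.
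\]
Where $\log|v|\leq\eps^2d$, this gives $P^2\leq C\eps^2d^{-1}|v|^2(1+\log_+|v|)$. Where $\log|v|>\eps^2d$ and $|v|\leq2|v'|$, it gives $P\leq Ce^{-1/(2\eps)}|v'|^{1+1/\ell}$. On these two sets $P$ has $L^2(\gamma)$-norm $O(\eps\sqrt{N/d})$, by the inequalities of Gross and of Nelson, respectively. Their contribution to \eqref{eq:P} is thus $O(\eps N)$.

On the remaining set $|F|\geq1$ and $|v|\leq2|v''|$. There
\[
 0\leq U^\lambda-e^{-\lambda\rho}\leq\min\big(U^\lambda,\ \lambda(2U^b+|\rho|)\big),
\]
so $P\leq C(1+U^b)(1+|\rho|)|v''|$. We expand $\rho v''$ by \eqref{eq:ops} and apply the Cauchy--Schwarz inequality with the weight $1+U^b$. Lemma \ref{lem:Stein} then completes the proof of \eqref{eq:P}.

\emph{Step 2.} We write $e^{-\lambda\rho}=1-\lambda(\rho+\chi_0)$ and $\rho e^{-\lambda\rho}=\rho+\chi_1$, where $|\chi_j|\leq C\min(|\rho|,\rho^2)$. The term $1$ contributes nothing, because $\langle\Delta F_\theta,F_\theta\rangle=0$ for every $\theta$. It remains to average
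\[
 \langle\Delta F_\theta,\rho F_\theta\rangle+\langle\Delta F_\theta,\chi_j\rangle+\langle\Delta F_\theta,\chi_jv_\theta\rangle
\]
against $\Phi^{-\lambda}w^{1-\lambda}$. The moments of $\rho$ satisfy $\|\rho\|_{L^p(\gamma)}\leq C\sqrt{p/d}$ for $2\leq p\leq d$. H\"older's and Nelson's inequalities give $\|\rho^2v'_\theta\|\leq C\sqrt{\ell/d}\,\|\rho v'_\theta\|$. So the third term is at most $C\sqrt Y(\|\rho^2v'_\theta\|+\|\rho v''_\theta\|)=O(\eps N)$.

The first two terms are $O(\sqrt{N(N+1)})$ for each $\theta$. Their unweighted means are $Y/d$ and $0$, by \eqref{eq:ops} and because $\Delta F_\theta$ has no constant Fourier mode. By \eqref{eq:small} and $|\Phi-1|\leq\eps_0$, the weight changes these means by $O(\eps N)$.
\end{proof}

\begin{proposition}\label{prop:Y}
We have $Y\leq C\sqrt\eps\,dN$ and $|\EE k|\leq C\sqrt\eps\,N$.
\end{proposition}

\begin{proof}
Put $G=\Delta F$, $G^*=\Delta^*F$ and $k^*=\Delta^*F_\theta/F_\theta=d\rho-2\nu-k$. By Lemma \ref{lem:EL},
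\[
 0\leq\mathcal E(G)+\mathcal E(iG)=\mathcal E(G,G^*)-\mathcal E(iG,iG^*).
\]
Both $G$ and $G^*$ are orthogonal to $F$. In view of \eqref{eq:EL} the inequality therefore reads
\begin{equation}\label{eq:Ktest}
 2\alpha\Re\EE[kk^*]+(q-r)\Re\Av[w\,\EE_\theta k\,\EE_\theta k^*]\leq0 .
\end{equation}
By Lemma \ref{lem:lin}, $\EE|k|^2\leq Y$ and $\EE|\nu|^2\leq M$, we have
\[
 \Re\EE[kk^*]\geq Y-C\eps dN-2\sqrt{YM}-Y\geq-C\eps dN.
\]
Identity \eqref{eq:ibp2} gives $\EE_\theta k^*=\overline{\EE_\theta k}-\frac4q-2i\Im\EE_\theta\nu$. Hence
\[
 \Re(\EE_\theta k\,\EE_\theta k^*)\geq-\tfrac4q\Re\EE_\theta k-(\Im\EE_\theta\nu)^2 .
\]
We insert both bounds in \eqref{eq:Ktest} and use \eqref{eq:time} and $(q-r)/q=1-\lambda$. The result is $-(1-\lambda)\Re\EE k\leq C\lambda\eps N$. Lemma \ref{lem:lin} and \eqref{eq:gap} now give both claims, since $d^c\leq\eps^{-1/2}$.
\end{proof}

\begin{corollary}[Energy gap]\label{cor:gap}
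Either $F$ is constant or $N\geq1/\log d$.
\end{corollary}

\begin{proof}
Suppose $0<N<1/\log d$. By \eqref{eq:EL} we have $\EE\nu=N$, $\EE[e^{i\theta}\xi]=0$ and $\mathcal D(F)\leq0$. Lemma \ref{lem:var}~(3) and Proposition \ref{prop:Y} thus give $\EE|\Im\xi|^2=o(N)$.

On the other hand \eqref{eq:dir} shows that $\EE|\xi|^2\geq(1-C\alpha)N$. So Lemma \ref{lem:cont} applies to $G=aF/\sqrt N$. With $\int F\gamma\geq0$, the set $\{|F_\theta-1|>N^{1/4}\}$ has $E$-measure $O(\sqrt N)$. Hence both $F_\theta$ and $W$ are close to $1$ outside a set of $E^G$-measure $o(1)$. It follows that
\[
 \EE|\Im\xi|^2=\Av\|\Im\nabla F_\theta\|^2+o(N)=\tfrac12N+o(N),
\]
because $\nabla F_\theta$ contains only the frequencies $e^{-il\theta}$ with $l\geq1$. This is a contradiction.
\end{proof}

\section{The flow $F^{(s)}$}\label{sec:flow}

The generating function of the Hermite polynomials is $e_u(x)=\exp(u\cdot x-\frac12u\cdot u)$, $u\in\C^d$. It satisfies $ae_u=ue_u$ and $\langle e_u,e_v\rangle=e^{u\cdot\bar v}$. For $s\geq0$ and $z\in\C^d$ we define an operator on $\mathcal P$ by
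\begin{equation}\label{eq:T}
 T_{s,z}=e^{-s\cN/2}\exp\big(\sqrt{1-e^{-s}}\,z\cdot a\big),\qquad T_{s,z}e_u=e^{\sqrt{1-e^{-s}}\,z\cdot u}\,e_{e^{-s/2}u}.
\end{equation}
The linear and sesquilinear identities below are checked on the functions $e_u$, and they extend to $\mathcal P$ by differentiation in $u$.

Let $B$ be a complex Brownian motion in $\C^d$ whose coordinates have variance $s$ at time $s$. Write $T_s=T_{s,z}$, where $\sqrt{1-e^{-s}}\,z=\int_0^se^{-t/2}dB_t$. Then $z$ is a standard complex Gaussian vector, $aT_s=e^{-s/2}T_sa$, and
\begin{equation}\label{eq:SDE}
 d(T_sF)=aT_sF\cdot dB_s-\tfrac12\cN T_sF\,ds .
\end{equation}
All inner products $\langle T_sF,T_sG\rangle$ are martingales.

Let $F\in\mathcal P$ be a centered unit vector. We write $\bE$ for the expectation after the change of measure with density $\|T_sF\|^2$. Under $\bE$ the vector $m_s$ and the positive semidefinite matrix $\sM_s$ given by
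\[
 m_s=\frac{\langle T_saF,T_sF\rangle}{\|T_sF\|^2},\qquad (\sM_s)_{ij}=\frac{\langle T_sa_jF,T_sa_iF\rangle}{\|T_sF\|^2}
\]
are martingales. We put $\sC_s=\sM_s-\bar m_s\otimes m_s$.

Let $F^{(s)}$ be the vector $T_sF/\|T_sF\|$, centered by a Weyl operator. With $z_0=\sqrt{1-e^{-s}}\,\bar m$ we have
\[
 T_{s,z}D_m=e^{z\cdot\bar z_0-|z_0|^2/2}\,D_{e^{-s/2}m}\,T_{s,z-z_0}.
\]
The squared modulus of the scalar factor is the density of the shifted Gaussian measure. Hence $F^{(s)}$, up to phase, is a homogeneous Markov process under $\bE$. We put
\[
 N(s)=\bE N(F^{(s)}),\qquad J(s)=\bE J(F^{(s)}),\qquad R(s)=\bE|m_s|^2 .
\]

\begin{lemma}[Moments along the flow]\label{lem:flowmom}
Let $0<s\leq2$.
\begin{enumerate}
\item[\textup{(1)}] $R$ is non-decreasing, $N(s)=e^{-s}(N-R(s))\leq d/s$, and $R(s)\leq4sM$.
\item[\textup{(2)}] $\bE(\tr\sM_s)^2+\bE M(F^{(s)})\leq CM$ and $\bE Y(F^{(s)})\leq C(Y+M)$.
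\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat F=T_sF/\|T_sF\|$. Centering $\hat F$ replaces $a$ by $a-e^{-s/2}m_s$.

(1) The monotonicity and the identity follow from the martingale property. Since $T_{s,z}F$ is holomorphic in $z$, the Gaussian mean of $\|(\partial_z-\bar z)T_{s,z}F\|^2$ equals $d$. We have $\partial_zT_{s,z}=\sqrt{e^s-1}\,aT_{s,z}$, and $\|(a-m)\hat F\|$ is minimal when $m$ is the center. So $N(s)\leq d/(e^s-1)$.

Since $aF\perp F$, the projection of $T_saF$ onto the line through $T_sF$ has norm at most $\|T_saF-aF\|+\|aF\|\,\|T_sF-F\|$. The Gaussian mean of $\|T_sG-G\|^2$ is at most $s\|aG\|^2$. Thus $R(s)\leq2s(M+N^2)\leq4sM$.

(2) We have $\bE\|\cN\hat F\|^2\leq M$ and $\bE\|\Delta\hat F\|^2\leq Y$. Centering changes $\|\Delta\hat F\|$ and $\|a\otimes a\hat F\|$ by at most $3\|a\hat F\|^2\leq3\|\cN\hat F\|$, and it decreases $\|a\hat F\|$. Finally $\|\cN G\|^2=\|a\otimes aG\|^2+\|aG\|^2$ and $\tr\sM_s=e^s\|a\hat F\|^2$.
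\end{proof}

We measure the distance of the weight $Z$ from $1$ by
\[
 h(F)^2=E(\sqrt Z-1)^2,\qquad H(s)^2=\bE\,h(F^{(s)})^2 .
\]

\begin{proposition}[Growth along the flow]\label{prop:drift}
Let $0<\lambda\leq\kappa\leq1$ and $\lambda\leq b$. For $s\leq2$,
\[
 \frac d{ds}\bE\,\Phi_{\lambda,\kappa}(F^{(s)})\geq\frac{2\kappa}d\Big(2J(s)-CH(s)\sqrt{Y+M}-C\frac Nd-C\sqrt{\frac Nd}\Big).
\]
\end{proposition}

\begin{proof}
By the Markov property, Lemma \ref{lem:flowmom} and the Cauchy--Schwarz inequality it suffices to treat $s=0$. We apply It\^o's formula and \eqref{eq:SDE} to $\Psi^{q/2}\|\cdot\|^{2-q}$, which is homogeneous of degree two and has a bounded Hessian. It is a convex function of the pair $(\Psi,\|\cdot\|^2)$, whose drifts are $\Psi\mathcal D$ and $0$. So the derivative is at least $\frac q2\Phi_{\lambda,\kappa}\mathcal D$. By Lemma \ref{lem:var}~(3) this is at least
\begin{equation}\label{eq:three}
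 \frac{2\kappa}d\Big(2E[Z|\Im\xi|^2]+\Re E[Zk]-2\frac{|E[Ze^{i\theta}\xi]|^2}{EZ}\Big).
\end{equation}

Lemma \ref{lem:Stein} gives $h\leq2$ and, for every $G$,
\begin{equation}\label{eq:h}
 E\big[|Z-1|\,|G_\theta/F_\theta|\big]\leq3h\|G\|.
\end{equation}
Since $Ek=0$, we get $|E[Zk]|\leq3h\sqrt Y$. Since $E[e^{i\theta}\xi]=0$, the quotient in \eqref{eq:three} is at most $\min(9h^2N/EZ,\,2N)$. This is at most $Ch\sqrt M$, because $EZ\geq\frac14$ when $h\leq\frac12$.

Finally let $\omega=(1-Z)_+$, so that $E[Z|\Im\xi|^2]\geq J(F)-E[\omega|\xi|^2]$. We have $|\nabla\omega|\leq\alpha|2\Re\xi-x|$ and $E|2\Re\xi-x|^2\leq d+2N$. Integration by parts and \eqref{eq:h} give
\[
 E[\omega|\xi|^2]=\Re E[\omega\nu-\xi\cdot\nabla\omega]\leq3h\sqrt M+\alpha\sqrt{N(d+2N)}.\qedhere
\]
\end{proof}

\section{The best constant}\label{sec:main}

In this section we deduce Theorem A from Theorem B.

\begin{proof}[Proof of Theorem A]
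A maximizer exists by \cite{Shao}, and all Gaussians give the same value. So it suffices to show that a maximizer $F_*$, normalized as in Section \ref{sec:mom}, is constant. Suppose it is not. Then $N\geq1/\log d$ by Corollary \ref{cor:gap}.

We truncate the Hermite expansion of $F_*$, normalize and center. This gives a centered unit vector $F\in\mathcal P$ with $\Phi(F)\geq\Phi(F_*)-d^{-10}$, whose quantities $N$, $M$, $Y$ are as close as we wish to those of $F_*$. By Proposition \ref{prop:mom} it satisfies the hypotheses of Theorem B. Let $s$ be the time given by that theorem. We claim that
\begin{equation}\label{eq:claim}
 H(t)\sqrt{Y+M}\leq d^{-c/2}N\qquad(0\leq t\leq s).
\end{equation}
Granting this, Proposition \ref{prop:drift} with $\kappa=1$ and Theorem B give
\[
 \bE\,\Phi(F^{(s)})-\Phi(F)\geq\frac{2sN}d\big(2(\log d)^{-200}-Cd^{-c/2}\big)\geq d^{-8}.
\]
This contradicts the maximality of $F_*$. It remains to prove \eqref{eq:claim}. Note that $h^2=\Phi+1-2E\sqrt Z$.

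\emph{Small energy.} For every unit vector, \eqref{eq:Sob} gives $\Phi\leq1+C(N+1)/d$. Jensen's inequality gives $E\log Z\geq E\log U\geq-E\rho=-2N/d$, and hence $E\sqrt Z\geq1-N/d$. We apply this to $F^{(t)}$ and obtain $H(t)^2\leq C(N+1)/d$. By Proposition \ref{prop:Y} and \eqref{eq:small},
\[
 H(t)\sqrt{Y+M}\leq C\eps^{1/4}\sqrt{N(N+1)}\leq Cd^{-1/16000}N\sqrt{\log d},
\]
which proves \eqref{eq:claim}.

\emph{Large energy.} By Proposition \ref{prop:mom} and \eqref{eq:ops} we have $\sqrt{Y+M}\leq C(N+\sqrt{dN})\log d$. Therefore
\begin{equation}\label{eq:large}
 \sqrt{Y+M}\leq CNd^{1/400}\log d,\qquad s\sqrt{Y+M}\leq Cd\log d .
\end{equation}
We propagate \eqref{eq:flat} by means of an auxiliary functional. Let $\kappa=d^{-1/100}$ and $\lambda'=\min(\lambda,\kappa)$. We mark the objects belonging to $\Phi'=\Phi_{\lambda',\kappa}$ with a prime, and we put
\[
 \delta=\kappa^{-1}(1+\kappa\eps_0-\Phi').
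\]
For every unit vector, Lemma \ref{lem:Stein} gives $\delta\geq0$ and $EZ'^2\leq\Av\|U\|_b^{2\kappa}\leq1+2\kappa\eps_0$. Hence $h'^2\leq E(Z'-1)^2\leq2\kappa\delta$.

Now $\Phi'$ is either $EU^\kappa$ or $\Av A^\kappa$. In both cases \eqref{eq:flat} gives $\Phi'(F_*)\geq1-\kappa^2$, so we may assume $\delta(F)\leq2\kappa$. Let $\bar\delta=\sup_{t\leq s}\bE\,\delta(F^{(t)})$. Proposition \ref{prop:drift} for $\Phi'$ and \eqref{eq:large} yield
\[
 \bar\delta\leq2\kappa+C\sqrt{\kappa\bar\delta}\,\log d+C/d,\qquad\text{so that}\quad\bar\delta\leq C\kappa\log^2d .
\]

We return to the weight $Z$ of $\Phi$. H\"older's inequality gives $A'^3\leq\|U\|_{\lambda'/2}\|U\|_b^2$. So for every unit vector
\[
 E\sqrt Z\geq\Av\|U\|_{\lambda'/2}^{1/2}\geq\Av\frac{A'^{3/2}}{\|U\|_b}\geq\frac{(\Av A'^{3/4})^2}{1+\eps_0}\geq\frac{\Phi'^{3/(2\kappa)}}{1+\eps_0}\geq1-\tfrac32\delta-\eps_0 .
\]
Thus $h^2\leq3\delta+3\eps_0$, and $H(t)\leq Cd^{-1/200}\log d$. Together with \eqref{eq:large} this proves \eqref{eq:claim}.
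\end{proof}

\begin{remark}
The gap \eqref{eq:gap} is used in Proposition \ref{prop:flat}, Lemma \ref{lem:cont} and Proposition \ref{prop:Y}. Its role is to penalize superpositions of Gaussians of different widths. For $q=r$ we have $\lambda=1$, and these arguments give nothing.
\end{remark}

\section{Applications of entropy and optimal transport}\label{sec:OT}

In this section we prove Theorem B. The idea is as follows. If $J$ stays small, the densities $n_\theta$ satisfy an approximate Stein identity, and so they are close to a Gaussian after a slight smoothing. An entropy identity then shows that the energy hardly decreases along the flow. This is incompatible with Lemma \ref{lem:flowmom}~(1).

Let $F\in\mathcal P$ be a centered unit vector. It is convenient to use the time $\zeta=\frac12(1-e^{-s})\in[0,\frac14]$, and to write $R_\zeta=R(s)$, $J_\zeta=e^sJ(s)$ and $\sC_\zeta=\sC_s$. Put $\Gamma=2\Re\sC_0$. Then $\Gamma\geq0$, $\tr\Gamma=2N$ and $E[x\otimes x]=1+\Gamma$.

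For $0\leq\eta\leq1$ let $\mu^\eta_\theta$ be the law of $\sqrt\eta\,X+\sqrt{1-\eta}\,\mathcal Z$, where $X\sim n_\theta$ and $\mathcal Z\sim\gamma$ are independent. Let $\gamma_\Sigma$ be the centered Gaussian law with covariance $\Sigma$, and define
\begin{gather*}
 S(\eta)=\Av\KL(\mu^\eta_\theta|\gamma),\qquad S_0(\eta)=\tfrac12\tr\big(\eta\Gamma-\log(1+\eta\Gamma)\big),\\
 D(\eta)=S(\eta)-S_0(\eta)=\Av\KL(\mu^\eta_\theta|\gamma_{1+\eta\Gamma})\geq0 .
\end{gather*}

We give the pair $(x,z)$ the density $p=|T_{s,z}F_\theta(x)|^2$ with respect to the standard Gaussian measure, and we write $\bE_\theta$ for this expectation. Since $T_{s,z}F_\theta=(T_{s,e^{-i\theta}z}F)_\theta$, the notation $\bE=\Av\bE_\theta$ is consistent with Section \ref{sec:flow}. Put
\[
 z=\frac{y_1+iy_2}{\sqrt2},\qquad y_0=\frac{\sqrt{1-2\zeta}\,x+\sqrt\zeta\,y_1}{\sqrt{1-\zeta}} .
\]
By \eqref{eq:T} the generating function of $p$ is a product,
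\begin{equation}\label{eq:gen}
 T_{s,z}e_u(x)\,\overline{T_{s,z}e_v(x)}=e^{u\cdot\bar v}\;e_{\sqrt{1-\zeta}\,(u+\bar v)}(y_0)\;e_{i\sqrt\zeta\,(u-\bar v)}(y_2).
\end{equation}
Hence $p$ depends only on $(y_0,y_2)$, and the variables $x,y_0,y_1,y_2$ have the laws $\mu_\theta^{1-2\zeta}$, $\mu_\theta^{1-\zeta}$, $\mu^\zeta_\theta$, $\mu^\zeta_{\theta-\pi/2}$. With $\hat\xi=T_{s,z}aF_\theta/T_{s,z}F_\theta$ and $\omega=\Im\hat\xi$ we have
\begin{equation}\label{eq:score}
 \nabla_{y_0}\log p=2\sqrt{1-\zeta}\,\Re\hat\xi,\qquad \nabla_{y_2}\log p=-2\sqrt\zeta\,\omega .
\end{equation}
We split $\omega=\omega'+\omega''$, where $\omega'=\bE_\theta[\omega\,|\,z]=\Im(e^{-i\theta}m_s)$. Then
\begin{equation}\label{eq:split}
 \bE_\theta|\hat\xi|^2=N,\qquad \bE|\omega'|^2=\tfrac12R_\zeta,\qquad \bE|\omega''|^2=J_\zeta .
\end{equation}

\begin{lemma}[Entropy inequalities]\label{lem:entropy}
With $\delta(\zeta)=4\int_0^\zeta J_t\,dt$ we have
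\begin{enumerate}
\item[\textup{(1)}] $2N\zeta-S(\zeta)-\delta(\zeta)\leq S(1)-S(1-\zeta)\leq2N\zeta$,
\item[\textup{(2)}] $S(\zeta)\leq\int_0^\zeta R_t\,dt\leq S(\zeta)+\delta(\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_0(\zeta)$ and $K_1(\zeta)$ be the entropies of $(y_0,y_2)$ and of $(y_1,y_2)$ relative to the standard Gaussian, averaged over $\theta$. By \eqref{eq:gen},
\[
 \partial_\zeta p=-\frac1{2(1-\zeta)}\cN_{y_0}p+\frac1{2\zeta}\cN_{y_2}p,
\]
and the marginals satisfy equations of the same form. We integrate by parts, replacing $\log p$ by $\log(p+t)$ and letting $t\downarrow0$. Using \eqref{eq:score} and \eqref{eq:split} we find
\begin{gather*}
 K_0'=2\bE|\omega|^2-2\bE|\Re\hat\xi|^2=-2N+2R_\zeta+4J_\zeta,\qquad K_1'=2R_\zeta,\\
 S'(1-\zeta)\leq2\bE|\Re\hat\xi|^2\leq2N-R_\zeta .
\end{gather*}
Thus $K_1=2\int_0^\zeta R_t\,dt$ and $K_0=S(1)-2N\zeta+K_1+\delta$, and
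\begin{equation}\label{eq:upper}
 S(1)-S(1-\zeta)\leq2N\zeta-\tfrac12K_1 .
\end{equation}
The variables $y_1$ and $y_2$ are conditionally independent given $y_0$. Comparing mutual informations gives
\[
 K_0-S(1-\zeta)-S(\zeta)\geq K_1-2S(\zeta)\geq0 .
\]
These are the lower bounds in (1) and (2). The upper bounds follow from \eqref{eq:upper} and the lower bound in (1).
\end{proof}

Inequalities of the following kind, between the Wasserstein and Zolotarev distances, go back to Rio \cite{Rio}. We need a bound on the gradient of the test function as well.

\begin{lemma}\label{lem:dual}
Let $\mu,\mu'$ be probability measures with finite second moments. There is a $C^{1,1}$ function $\phi$ with $|\nabla^2\phi|\leq2$ such that
\[
 \int\phi\,d(\mu'-\mu)\geq\tfrac12\cW(\mu,\mu')^2,\qquad \int|\nabla\phi|^2d\mu\leq4\cW(\mu,\mu')^2 .
\]
\end{lemma}

\begin{proof}
An optimal coupling is supported on the subdifferential of a convex function $\psi$ (see \cite{Vil}). Put $\phi(v)=\min_x\big(\psi(x)+\frac12|x-2v|^2\big)-|v|^2$. A Moreau envelope has Hessian between $0$ and $1$, so $|\nabla^2\phi|\leq2$. For $x'\in\partial\psi(x)$ we have $\nabla\phi(\frac{x+x'}2)=x'-x$. Taylor's formula at the midpoint gives $\phi(x')-\phi(x)\geq\frac12|x'-x|^2$ and $|\nabla\phi(x)|\leq2|x'-x|$.
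\end{proof}

Let $L$ be a large number, $0<\tau\leq\frac14$ and $\sigma=L^{-40}\tau$. We call $F$ \emph{quiet} if
\begin{equation}\label{eq:quiet}
 R_\sigma\leq L^{-39}N,\qquad \bE|\sC_\sigma-\sC_0|_1\leq L^{-18}N,\qquad J_\sigma+\frac1\tau\int_0^\tau J_\zeta\,d\zeta\leq L^{-80}N.
\end{equation}
Let $P^\eta_t$ be the Ornstein--Uhlenbeck semigroup with generator
\[
 \mathcal A_\eta=(1+\eta\Gamma):\nabla^2-x\cdot\nabla
\]
and invariant measure $\gamma_{1+\eta\Gamma}$. We write $\mu P^\eta_t$ for its action on measures.

\begin{lemma}[Approximate Stein identity]\label{lem:SteinId}
Let $F$ be quiet, and let $(\eta,t)$ be $(\tau,1)$ or $(1-L^{-3}\tau,\tau^2)$. Then
\[
 \Av\cW(\mu^\eta_\theta,\mu^\eta_\theta P^\eta_t)^2\leq CL^{-18}\,t\eta N .
\]
\end{lemma}

\begin{proof}
We work at $\zeta=\sigma$, and we write $\eta_0=1-2\sigma$ and $y=y_2$.

\emph{Step 1.} Let $\phi(x)$ be smooth, and suppose that $\sG=\nabla^2\phi$ satisfies
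\begin{equation}\label{eq:test}
 |\sG|\leq1,\qquad \bE_\theta|\sG|_{HS}^2\leq CL^{43}\sigma N .
\end{equation}
Replace $u,v$ by $e^{-i\theta}u,e^{-i\theta}v$ in \eqref{eq:gen} and differentiate. This gives
\begin{equation}\label{eq:wave}
\begin{aligned}
 \partial_\theta\bE_\theta\phi&=2\sqrt{\eta_0}\,\bE_\theta[\nabla\phi\cdot\omega],\\
 \partial_\theta^2\bE_\theta\phi&=-\bE_\theta\cN\phi+\frac{\eta_0}\sigma\bE_\theta[\sG:(y\otimes y-1)].
\end{aligned}
\end{equation}
Differentiating $\log\|T_{s,z}F_\theta\|^2$ twice in $y$ shows that $\nabla_y\omega'=-\sqrt\sigma\Re(\sC_\sigma-\sD)$, where $\sD_{ij}=e^{s-2i\theta}\langle a_ia_jF^{(s)},F^{(s)}\rangle$. Two Gaussian integrations by parts in $y$, using \eqref{eq:score}, now yield
\begin{equation}\label{eq:twoibp}
\begin{aligned}
 \frac1\sigma\bE_\theta[\sG:(y\otimes y-1)]&=-\frac2{\sqrt\sigma}\bE_\theta[\sG y\cdot\omega]\\
 &=\bE_\theta\Big[2\sG:\Re(\sC_\sigma-\sD)+4\sG\omega\cdot\omega'-\frac2{\sqrt\sigma}\sG y\cdot\omega''\Big].
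\end{aligned}
\end{equation}
In the same way $\bE_\theta|\sG y|^2=\bE_\theta|\sG|_{HS}^2-2\sqrt\sigma\,\bE_\theta[\sG\omega\cdot\sG y]$, so $\bE_\theta|\sG y|^2\leq CL^{43}\sigma N$.

To estimate the term with $\sD$, consider any centered unit vector $F'$ and a constant real symmetric matrix $\sG_0$ with $|\sG_0|\leq1$. The number $\beta=\sG_0:\langle a\otimes aF',F'\rangle$ satisfies $\Im(e^{-2i\theta}\beta)=E_\theta[\sG_0x\cdot\Im\xi]$, where $E_\theta$ and $\xi$ belong to $F'$. By \eqref{eq:Tal},
\[
 |\beta|^2\leq CJ(F')\big(|\sG_0|_{HS}^2+N(F')\big).
\]
We use this with $F'=F^{(s)}$ and $\sG_0=\bE_\theta[\sG\,|\,z]$. Then \eqref{eq:wave} and \eqref{eq:twoibp} give
\begin{equation}\label{eq:approx}
 \big|\partial_\theta^2\bE_\theta\phi-\bE_\theta\mathcal A_{\eta_0}\phi\big|\leq\mathcal R(\theta),
\end{equation}
where
\[
 \mathcal R(\theta)=C\Big(\sqrt{L^{43}N(\bE_\theta|\omega''|^2+J_\sigma)}+\sqrt{NR_\sigma}+\bE|\sC_\sigma-\sC_0|_1\Big).
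\]
This does not depend on $\phi$, and $\Av\mathcal R\leq CL^{-18}N$ by \eqref{eq:quiet}.

\emph{Step 2.} Put $\varrho=\eta/\eta_0<1$ and $v(\theta)=(\bE_\theta|\omega|^2)^{1/2}\leq\sqrt N$. By \eqref{eq:split} and \eqref{eq:quiet} we have $\Av v^2\leq L^{-38}N$. The first equation in \eqref{eq:wave} is a continuity equation. So the curve $\theta\mapsto\mu^\eta_\theta$ has Wasserstein speed at most $2\sqrt\eta\,v(\theta)$.

Moreover $I(\mu^\eta_\theta|\gamma)\leq4\eta N$, and $P^\eta_u$ differs from the standard Ornstein--Uhlenbeck semigroup by an independent noise of covariance at most $2u\eta\Gamma$. Hence
\begin{equation}\label{eq:move}
 \cW(\mu^\eta_\theta,\mu^\eta_{\theta'}P^\eta_u)^2\leq Ct\eta N\qquad\text{for }0\leq u\leq t,\ |\theta-\theta'|\leq2\sqrt t .
\end{equation}

Fix $\theta$. Let $\chi$ be a smooth probability density on $[-\sqrt t,\sqrt t]$ with $|\chi'|\leq C/t$, and put $\bar\mu=\int\chi(\vartheta)\mu^\eta_{\theta+\vartheta}\,d\vartheta$. Let $\phi$ be the function of Lemma \ref{lem:dual} for the pair $\bar\mu,\bar\mu P^\eta_t$, and put $\psi=t^{-1}\int_0^tP^\eta_u\phi\,du$. Then $|\nabla^2\psi|\leq2$ and
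\begin{equation}\label{eq:W}
 \tfrac12\cW(\bar\mu,\bar\mu P^\eta_t)^2\leq t\int\mathcal A_\eta\psi\,d\bar\mu .
\end{equation}
Since $\nabla\phi$ is Lipschitz, \eqref{eq:move} gives $\int|\nabla\psi|^2d\mu^\eta_{\theta+\vartheta}\leq Ct\eta N$ for $|\vartheta|\leq\sqrt t$.

Let $\tilde\psi(x)=\int\psi(\sqrt\varrho\,x+\sqrt{1-\varrho}\,x')\gamma(x')\,dx'$. For every $\theta'$ we have $\int\mathcal A_\eta\psi\,d\mu^\eta_{\theta'}=\bE_{\theta'}\mathcal A_{\eta_0}\tilde\psi$. Also $|\nabla^2\tilde\psi|\leq2\varrho$, and for $\theta'=\theta+\vartheta$
\[
 \bE_{\theta'}|\nabla\tilde\psi|^2\leq C\varrho\,t\eta N,\qquad \bE_{\theta'}|\nabla^2\tilde\psi|^2_{HS}\leq\frac{C\varrho^2}{1-\varrho}\,t\eta N\leq C\varrho^2L^{43}\sigma N .
\]
The Hilbert--Schmidt bound uses integration by parts in $x'$ and Bessel's inequality. So $\tilde\psi/(2\varrho)$ satisfies \eqref{eq:test}. We integrate \eqref{eq:approx} against $\chi$, move one derivative onto $\chi$, and use \eqref{eq:wave}. This gives
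\[
 \int\mathcal A_\eta\psi\,d\bar\mu\leq C\eta\int\Big(\chi(\vartheta)\mathcal R(\theta+\vartheta)+|\chi'(\vartheta)|\sqrt{tN}\,v(\theta+\vartheta)\Big)d\vartheta .
\]
The mean of the right hand side over $\theta$ is at most $CL^{-18}\eta N$. By the speed bound $\Av\cW(\bar\mu,\mu^\eta_\theta)^2\leq CL^{-38}t\eta N$. Since $P^\eta_t$ contracts $\cW$, the lemma follows from \eqref{eq:W}.
\end{proof}

\begin{proposition}\label{prop:quiet}
If $F$ is quiet, then $\tau N+R_{\tau/2}\leq CN/L$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the mean over $\theta$ of the Fisher information matrices of $\mu^\eta_\theta$, and let $\Sigma=1+\eta\Gamma$. Then $\mathcal F\leq\Sigma$. For $\eta=1$ this holds because the Fisher matrix of $n_\theta$ is bounded by the second moment matrix of $X_{\theta+\pi/2}$. For $\eta<1$ it follows from the Blachman--Stam inequality. Hence
\[
 \Av I(\mu^\eta_\theta|\gamma_\Sigma)=\tr(\mathcal F-\Sigma^{-1})\leq4\eta N .
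\]
We combine Lemma \ref{lem:SteinId} with the HWI inequality \cite{OV} in the form
\[
 \KL(\mu|\gamma_\Sigma)-\KL(\mu'|\gamma_\Sigma)\leq\cW(\mu,\mu')\,I(\mu|\gamma_\Sigma)^{1/2}.
\]
First take $(\eta,t)=(\tau,1)$. The operator $P^\eta_1$ contracts the relative entropy by the factor $e^{-2}$, so
\begin{equation}\label{eq:coarse}
 D(\tau)\leq CL^{-9}\tau N .
\end{equation}

We now estimate $D(1)-D(1-\tau)$ from both sides. Sums run over the eigenvalues $g$ of $\Gamma$, and we put $\hat g=g+\frac g{1+g}\in[g,2g]$ and $\beta=\tau(1+g)$. By Lemma \ref{lem:entropy}~(1), \eqref{eq:quiet} and \eqref{eq:coarse},
\begin{equation}\label{eq:lower}
\begin{aligned}
 D(1)-D(1-\tau)&\geq\frac12\sum\Big(\log(1+\tau g)-\log\Big(1-\frac{\tau g}{1+g}\Big)\Big)-D(\tau)-\delta(\tau)\\
 &\geq\frac\tau2\sum\frac{\hat g}{1+\beta}-CL^{-9}\tau N .
\end{aligned}
\end{equation}

For the upper bound take $\eta=1-L^{-3}\tau$ and $t=\lceil2L^6\rceil\tau^2$. Put $\mu'_\theta=\mu^\eta_\theta P^\eta_t$ and $D'=\Av\KL(\mu'_\theta|\gamma_\Sigma)$. By Lemma \ref{lem:entropy}~(1) we have $D(1)-D(\eta)\leq2L^{-3}\tau N$. By Lemma \ref{lem:SteinId}, the triangle inequality over $\lceil2L^6\rceil$ steps and the HWI inequality, we have $D(\eta)-D'\leq CL^{-3}\tau N$.

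Let $\upsilon=e^{2t}-1\geq4L^6\tau^2$, and let $\mathcal F'$ be the mean Fisher matrix of the $\mu'_\theta$. The Fisher matrix of a sum of independent vectors is at most $\mathsf B\mathcal F_1\mathsf B^T+(1-\mathsf B)\mathcal F_2(1-\mathsf B)^T$ for every matrix $\mathsf B$. We average this over $\theta$, use $\mathcal F\leq\Sigma$ and optimize in $\mathsf B$. The result is $\mathcal F'\leq(1+\upsilon)\Sigma(1+\upsilon\Sigma^2)^{-1}$. Since $\Sigma\geq\frac12(1+\Gamma)$, it follows that
\[
 \Av I(\mu'_\theta|\gamma_\Sigma)\leq\tr\frac{\Sigma-\Sigma^{-1}}{1+\upsilon\Sigma^2}\leq\sum\frac{\hat g}{1+L^6\beta^2}.
\]

Now convolve both $\mu'_\theta$ and $\gamma_\Sigma$ with the isotropic Gaussian of variance $u=\tau/(1-\tau)$. The mean relative entropy becomes at most $D(1-\tau)$. This is the data processing inequality, because the new pair arises from $(\mu^{1-\tau}_\theta,\gamma_{1+(1-\tau)\Gamma})$ by a dilation and a further Gaussian convolution. On the other hand, Fisher information relative to a Gaussian does not increase when both measures follow the heat flow. So by de Bruijn's identity the entropy has dropped by at most $\frac u2\Av I(\mu'_\theta|\gamma_\Sigma)$. Altogether
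\[
 D(1)-D(1-\tau)\leq\frac\tau{2(1-\tau)}\sum\frac{\hat g}{1+L^6\beta^2}+CL^{-3}\tau N .
\]

Comparing this with \eqref{eq:lower} we obtain
\[
 \sum\hat g\Big(\frac1{1+\beta}-\frac1{(1-\tau)(1+L^6\beta^2)}\Big)\leq CL^{-3}N .
\]
Note that $\tau\leq\beta$. The bracket is at least $-6L^{-3}$ if $\beta\leq2L^{-3}$, and at least $\frac1{2(1+\beta)}$ otherwise. Hence the eigenvalues with $\beta>2L^{-3}$ and $\tau g\leq L^2$ have sum at most $CN/L$.

By Lemma \ref{lem:entropy}~(2) we also have $\frac18\sum\min(\sigma g,\sigma^2g^2)\leq S_0(\sigma)\leq\sigma R_\sigma$. So the eigenvalues with $\tau g>L^2$ have sum at most $8L^{38}R_\sigma\leq8N/L$. We conclude that
\[
 \sum g\min(1,\beta)\leq CN/L .
\]
This implies $\tau N\leq CN/L$ and $S_0(\tau)\leq C\tau N/L$. Finally, Lemma \ref{lem:entropy}~(2) and \eqref{eq:coarse} give
\[
 \tfrac\tau2R_{\tau/2}\leq S_0(\tau)+D(\tau)+\delta(\tau)\leq C\tau N/L.\qedhere
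\]
\end{proof}

\begin{proof}[Proof of Theorem B]
We return to the time variable $s$. Let $L=\log^2d$ and $T_0=\min(\frac1{12},\frac dN)$. Consider the times $T=2^{-j}T_0$ with $0\leq j\leq j_0=\lceil4\log_2d\rceil$. All numbers $14T$ lie in the range allowed in the theorem. Suppose that the conclusion fails for each of them, so that
\begin{equation}\label{eq:fail}
 \int_0^{14T}J(s)\,ds\leq14\,TNL^{-100}.
\end{equation}

Fix $T$ and put $\tau=1-e^{-3T}\leq\frac14$. Then $\zeta=\tau/2$ corresponds to the time $3T$, and $\zeta=\tau$ to a time at most $12T$. The value $\zeta=\sigma$ corresponds to a time $s'\leq12L^{-40}T$. Let $s$ be uniformly distributed in $[T,2T]$. We estimate the means of the left hand sides of \eqref{eq:quiet} for the vector $F^{(s)}$, using the Markov property.

The first mean is at most the average of $R(s+s')-R(s)$. This is at most $CL^{-40}N$, because $R$ is monotone and bounded by $N$. The third mean is at most $CL^{-100}N$, by \eqref{eq:fail}.

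For the second one put $\mathcal S(s)=\bE\tr\sM_s\log(\sM_s/N)$. By Jensen's inequality and Lemma \ref{lem:flowmom}~(2),
\[
 -N\log d\leq\mathcal S(s)\leq N\log(CM/N^2)\leq CN\log d .
\]
As $\sM_s$ is a martingale, $(\mathcal S(s+s')-\mathcal S(s))/N$ is the relative entropy of the matrix-valued densities $\sM_{s+s'}/N$ and $\sM_s/N$. The quantum Pinsker inequality (see \cite{OP}) gives
\[
 \big(\bE|\sM_{s+s'}-\sM_s|_1\big)^2\leq2N\big(\mathcal S(s+s')-\mathcal S(s)\big).
\]
The increment of $\bar m_s\otimes m_s$ has expected trace norm at most $2\sqrt{N(R(s+s')-R(s))}$. So the second mean is at most $CL^{-20}N\sqrt{\log d}\leq CL^{-19}N$.

If $F^{(s)}$ is not quiet, then one of the three inequalities \eqref{eq:quiet} is reversed. The event that $F^{(s)}$ is not quiet therefore contributes at most $CN/L$ to the mean of $N(F^{(s)})$. If $F^{(s)}$ is quiet, then by Proposition \ref{prop:quiet} and Lemma \ref{lem:flowmom}~(1) it loses at most the fraction $C/L$ of its energy, in the mean, during the next $3T$ units of time. Since $N(\cdot)$ is non-increasing, we conclude that
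\[
 N(2T)-N(4T)\leq CN/L .
\]
Summing over $j$ gives $N(2^{1-j_0}T_0)-N(4T_0)\leq CN/\log d$.

But Lemma \ref{lem:flowmom}~(1) and $M\leq d^2N^2$ give $N(2^{1-j_0}T_0)\geq(1-C/d)N$, whereas $N(4T_0)\leq e^{-1/3}N$. For large $d$ this is a contradiction.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{Bec} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. \textbf{102} (1975), 159--182.

\bibitem{Bel} V. P. Belavkin, \emph{A new wave equation for a continuous nondemolition measurement}, Phys. Lett. A \textbf{140} (1989), 355--358.

\bibitem{BBCH} J. Bennett, N. Bez, A. Carbery and D. Hundertmark, \emph{Heat-flow monotonicity of Strichartz norms}, Anal. PDE \textbf{2} (2009), 147--158.

\bibitem{Car} E. Carneiro, \emph{A sharp inequality for the Strichartz norm}, Int. Math. Res. Not. (2009), 3127--3145.

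\bibitem{CS} P. Constantin and J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. \textbf{1} (1988), 413--439.

\bibitem{Eld} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.

\bibitem{Fos} D. Foschi, \emph{Maximizers for the Strichartz inequality}, J. Eur. Math. Soc. \textbf{9} (2007), 739--774.

\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. \textbf{176} (2012), 349--381.

\bibitem{Gon} F. Gon\c{c}alves, \emph{Orthogonal polynomials and sharp estimates for the Schr\"odinger equation}, Int. Math. Res. Not. (2019), 2356--2383.

\bibitem{GNO} F. Gon\c{c}alves, G. Negro and D. Oliveira e Silva, \emph{Gaussians do not always maximize mixed-norm Strichartz inequalities for the Schr\"odinger equation}, arXiv:2609.11644.

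\bibitem{HZ} D. Hundertmark and V. Zharnitsky, \emph{On sharp Strichartz inequalities in low dimensions}, Int. Math. Res. Not. (2006), Art. ID 34080.

\bibitem{Iva} M. N. Ivaki, \emph{Stability of the Blaschke--Santal\'o inequality in the plane}, Monatsh. Math. \textbf{177} (2015), 451--459.

\bibitem{Jan} S. Janson, \emph{On complex hypercontractivity}, J. Funct. Anal. \textbf{151} (1997), 270--280.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{LNP} M. Ledoux, I. Nourdin and G. Peccati, \emph{Stein's method, logarithmic Sobolev and transport inequalities}, Geom. Funct. Anal. \textbf{25} (2015), 256--306.

\bibitem{OP} M. Ohya and D. Petz, \emph{Quantum entropy and its use}, Springer, 1993.

\bibitem{OV} F. Otto and C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. \textbf{173} (2000), 361--400.

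\bibitem{OT} T. Ozawa and Y. Tsutsumi, \emph{Space-time estimates for null gauge forms and nonlinear Schr\"odinger equations}, Differential Integral Equations \textbf{11} (1998), 201--222.

\bibitem{Rio} E. Rio, \emph{Upper bounds for minimal distances in the central limit theorem}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{45} (2009), 802--817.

\bibitem{Shao} S. Shao, \emph{Maximizers for the Strichartz inequalities and the Sobolev--Strichartz inequalities for the Schr\"odinger equation}, Electron. J. Differential Equations (2009), no. 3; arXiv:0809.0153.

\bibitem{Ste} E. M. Stein, \emph{Interpolation of linear operators}, Trans. Amer. Math. Soc. \textbf{83} (1956), 482--492.

\bibitem{Str} R. S. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. \textbf{44} (1977), 705--714.

\bibitem{Vil} C. Villani, \emph{Topics in optimal transportation}, American Mathematical Society, 2003.

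\end{thebibliography}

\end{document}
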